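\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathscr P}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ab}{\mathfrak a}
\newcommand{\op}{\boldsymbol\rho}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\init}{\mathrm{in}}
\newcommand{\Wh}{W_{2,\hbar}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\la}{\lessapprox}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{\textit{Step #1.}}}
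\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Global propagation of moments for the Hartree equation]
{Global Propagation of Moments and Semiclassical Limit for the Hartree Equation with Singular Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hartree equation propagates the velocity moments of every real order $n\geq2$, for all times and uniformly in the Planck constant, when the interaction is $\pm|x|^{-a}$ with $0<a<\min(d-1,2)$. The initial data may be large. In dimension three, this covers the Coulomb potential and every inverse power law with a locally integrable force, and the range is sharp in the attractive case. The main tool is a space-time bound on the density, obtained by using an optimal transport map as a Morawetz multiplier. This bound also gives the semiclassical limit to the Vlasov--Poisson equation for all times, at the optimal rate in the Golse--Paul pseudo-distance, with no assumption on quantum moments beyond the energy.
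\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

Let $d\geq2$ and let $K$ be a real and even function on $\R^d$. In the mean-field regime, quantum particles interacting through $K$ are described by a density operator $\op$ which solves
\begin{equation}\tag{Hartree}\label{eq:Hartree}
 i\hbar\,\partial_t\op=[H,\op],\qquad H=\tfrac12|\opp|^2+V,\qquad V=K*\rho .
\end{equation}
Here $\opp=-i\hbar\nabla$, $h=2\pi\hbar$ is the Planck constant and $\rho$ is the diagonal of the kernel of $\op$. We write $E=-\nabla V$. The corresponding classical model is
\begin{equation}\tag{Vlasov}\label{eq:Vlasov}
 \partial_tf+\xi\cdot\nabla_xf+E_f\cdot\nabla_\xi f=0,\qquad E_f=-\nabla K*\rho_f,\qquad \rho_f=\int f\dd\xi .
\end{equation}
We look for bounds independent of $\hbar$ on the velocity moments
\[
 M_n(t):=\Tr\big(|\opp|^n\op(t)\big),
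\]
and for the rate at which $\op$ approaches $f$ when $\hbar\to0$.

For the Coulomb potential in dimension $3$, the classical moments are propagated for all times by the theorem of Lions and Perthame \cite{LPe}. The quantum problem was studied by Lafleche \cite{Laf}. For $K=\pm|x|^{-a}$, he obtained global bounds on the moments of even order up to $a=\frac{2(d-1)}{d+2}$, and local bounds up to $a=\frac{4(d-1)}{d+4}$. When $d=3$ these thresholds are $\frac45$ and $\frac87$, and the global bound in the Coulomb case was left open. It was then proved for a class of concentrated initial data in \cite{Laf2}. Chong, Lafleche and Saffirio \cite{CLS} treated the Hartree--Fock equation, for potentials less singular than the Coulomb one.

The semiclassical limit was obtained by compactness by Lions and Paul \cite{LPa}. Golse and Paul \cite{GP} made it quantitative for Lipschitz forces by means of a transport pseudo-distance. Their method was extended to the Coulomb potential in \cite{Laf}, and Iacobelli and Lafleche \cite{IL} reached an almost optimal rate. These two Coulomb results need an $L^\infty$ bound on $\rho$, uniform in $\hbar$. For general data, such a bound was available only for short times, under assumptions on high moments and on weighted operator norms. In strong topologies, global estimates are due to Lafleche and Saffirio \cite{LS}; see also \cite{CY}. They require $f$ to be regular and $\op^\init$ to be close to its quantization in a Schatten norm.

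The classical theory has recently progressed through the compensated integrability of Serre \cite{Ser1,Ser2}. Wang \cite{Wang} deduced from it that $\rho_f\in L^2_{t,x}$ for the Vlasov--Poisson equation in dimension $3$. Katriadakis \cite{Kat} applied the analogous estimate to the most accelerated particles, and obtained global solutions in dimension $d\geq4$ for $a<2$, and for the repulsive Coulomb potential in dimension $4$. These arguments rely on the positivity of the tensor $\int(1,\xi)\otimes(1,\xi)f\dd\xi$, which fails for Wigner transforms. The second one also uses characteristics. We show that, for a suitable multiplier, the term responsible for the lack of positivity can be absorbed with a coercive remainder.

\subsection{Notations and tools}

\subsubsection{Density operators}
We denote by $\PP$ the set of nonnegative operators on $L^2(\R^d)$ of trace one. A nonnegative trace class operator $\gamma=\sum_k\lambda_k|\psi_k\rangle\langle\psi_k|$ is represented by the function $\Psi=(\sqrt{\lambda_k}\psi_k)_k\in L^2(\R^d,\ell^2)$. Conversely, every $\Psi=(\Psi^k)_k$ in this space defines the operator $\sum_k|\Psi^k\rangle\langle\Psi^k|$. When $\Psi\in H^1$ we set
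\[
 \rho_\gamma=|\Psi|^2,\qquad j_\gamma=\re\langle\Psi,\opp\Psi\rangle,\qquad
 (\Pi_\gamma)_{\alpha\beta}=\re\langle\opp_\alpha\Psi,\opp_\beta\Psi\rangle ,
\]
where $\langle\cdot,\cdot\rangle$ is the scalar product of $\ell^2$, antilinear on the left. These functions depend linearly on $\gamma$. The quantum counterpart of the bound $f\leq\Lambda$ is the operator inequality $\gamma\leq\Lambda h^d$, written $\|\gamma\|_{\mathcal L^\infty}\leq\Lambda$ in \cite{Laf}.

\subsubsection{Interaction kernels}
Define $\bb:=\max(1,\frac d3)$ and $\frac1\ab:=\frac1\bb-\frac1d$. We assume \emph{one} of the two conditions
\begin{gather}
 K\in W^{1,\bb}(\R^d)+W^{1,\infty}(\R^d),\label{hyp:K}\\
 d\geq4\quad\text{and}\quad K=|x|^{-2}.\label{hyp:K2}
\end{gather}
The first one holds for $K=\pm|x|^{-a}$ when $0<a<\min(d-1,2)$. In both cases, an initial datum $\op^\init\in\PP$ with $M_2(0)<\infty$ generates a unique global solution with $\Psi\in C(\R_+,H^1)$; see Section~\ref{sec:laws}. This is the solution considered below.

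\subsubsection{Semiclassical Wasserstein pseudo-distance}
Following \cite{GP}, a coupling of a probability density $f$ on $\R^{2d}$ and of $\op\in\PP$ is a measurable family of nonnegative operators $\Upsilon(z)$, $z=(x,\xi)$, such that $\Tr\Upsilon(z)=f(z)$ and $\int\Upsilon(z)\dd z=\op$. Denoting the quantum position by $y$, one sets
\[
 \Wh(f,\op)^2:=\inf_\Upsilon\int\Tr\big((|y-x|^2+|\opp-\xi|^2)\Upsilon(z)\big)\dd z .
\]
By \cite{GP}, $\Wh(f,\op)^2\geq d\hbar$, and the Husimi transform $\tilde f_\hbar$ of $\op$ satisfies $W_2(f,\tilde f_\hbar)^2\leq\Wh(f,\op)^2+d\hbar$.

\subsection{Main results}

\begin{theorem}\label{th:moments}
Let $d\geq2$, assume \eqref{hyp:K} or \eqref{hyp:K2}, and let $n\geq2$ and $\Lambda,M>0$ be real numbers. There exist $C$ and $\kappa$, depending only on $d,K,n,\Lambda,M$, with the following property. For every $\hbar>0$ and every $\op^\init\in\PP$ such that $\op^\init\leq\Lambda h^d$ and $M_n(0)\leq M$, the solution of \eqref{eq:Hartree} satisfies
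\[
 M_n(t)\leq C\,(1+t)^\kappa\qquad\text{for all }t\geq0 .
\]
\end{theorem}

\begin{remark}
For $K=\pm|x|^{-a}$ with $a>0$, the ranges of global propagation compare as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Dimension & Threshold in \cite{Laf} & Theorem~\ref{th:moments}\\ \hline
$d=2$ & $1/2$ & $a<1$\\
$d=3$ & $4/5$ & $a<2$\\
$d\geq4$ & $2(d-1)/(d+2)$ & $a<2$, and $a=2$ if repulsive\\ \hline
\end{tabular}
\end{center}
The Coulomb potential is thus included with both signs when $d=3$, and with the repulsive sign when $d=4$. When $d\leq3$, we reach every $a>0$ for which $\nabla K$ is locally integrable.
\end{remark}

\begin{remark}
The theorem is false for $K=-|x|^{-2}$ and $d\geq3$. Indeed, the virial identity then reads $\frac{\mathrm d^2}{\mathrm dt^2}\Tr(|x|^2\op)=2(M_2+\int\rho V)$, and the right-hand side is conserved. It is negative for a uniform superposition of Gaussian coherent states over $\{|x|\leq1,|\xi|\leq\delta\}$, if $\delta$ is small and fixed and $\hbar$ is small. So $M_2$ blows up in finite time.
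\end{remark}

The starting point is a quantum version of the estimate of \cite{Wang,Kat}.

\begin{theorem}\label{th:spacetime}
Under the assumptions of Theorem~\ref{th:moments} with $n=2$, there exists $C=C(d,K,\Lambda,M)$ such that for all $T>0$
\[
 \int_0^T\!\!\int_{\R^d}\rho^{1+3/d}\dd x\dd t\leq C\,(1+T).
\]
\end{theorem}

This bound is enough to pass to the semiclassical limit.

\begin{theorem}\label{th:CV}
Let $d=3$, $K=\pm|x|^{-a}$ with $0<a\leq1$, and $T,R>0$. Let $f$ be a solution of \eqref{eq:Vlasov} on $[0,T]$ which is a bounded probability density and vanishes for $|\xi|>R$. Let $\op$ solve \eqref{eq:Hartree} with $\op^\init\in\PP$, $\op^\init\leq\Lambda h^3$ and $w:=\Wh(f^\init,\op^\init)\leq1$. Then for $t\in[0,T]$
\begin{equation}\label{eq:CVlog}
 \Wh(f(t),\op(t))\leq w\,e^{C\sqrt{1+|\ln w|}},
\end{equation}
where $C$ depends only on $a,T,R,\Lambda$ and $\|f\|_{L^\infty}$. If moreover $\nabla E_f\in L^1([0,T],L^\infty)$, then
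\begin{equation}\label{eq:CVlin}
 \Wh(f(t),\op(t))\leq C'\,\Wh(f^\init,\op^\init),
\end{equation}
where $C'$ depends also on the norm of $\nabla E_f$ in this space.
\end{theorem}

\begin{remark}
In the Coulomb case, the assumptions on $f$ hold for every $T$ if $f^\init$ is bounded with compact support \cite{LPe}, and the field is Lipschitz if $f^\init\in C^1_c$ \cite{Pf}. For $a<1$ the field of a bounded density is always Lipschitz. If $\op^\init$ is the superposition of Gaussian coherent states with weight $f^\init$, one can take $\Lambda=\|f^\init\|_{L^\infty}$, and $w\leq C\sqrt\hbar$. Then \eqref{eq:CVlin} gives the rate $\sqrt\hbar$, which is optimal since $\Wh^2\geq3\hbar$. The modulus in \eqref{eq:CVlog} is that of \cite{IL}; what is new there is that no bound on $\|\rho\|_{L^\infty}$ or on higher moments is assumed.
\end{remark}

\begin{remark}
We do not treat repulsive potentials with $a>2$, data bounded only in a Schatten norm of finite index, or the rate of convergence for $a>1$. Unlike \cite{Laf,IL}, Theorem~\ref{th:CV} asks the classical solution to have bounded velocities. On the other hand, it is pointed out in \cite{Laf} that the Coulomb convergence theorem of that paper holds for all times once $M_4$ is propagated globally, and Theorem~\ref{th:moments} provides this.
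\end{remark}

In Section~\ref{sec:ineq} we prove a Lieb--Thirring inequality whose coefficients are the Hessian of a convex function. Section~\ref{sec:laws} collects the conservation laws. Section~\ref{sec:spacetime} contains the proof of Theorem~\ref{th:spacetime} and of a version localized in momentum. Theorems~\ref{th:moments} and~\ref{th:CV} are proved in Sections~\ref{sec:moments} and~\ref{sec:coupling}, which are independent of each other.

\section{Kinetic quantum inequalities}\label{sec:ineq}

In this section, $c$ and $C$ are positive constants depending only on $d$. We first recall an argument of Rumin \cite{Rum}. Let $A\geq0$ be self-adjoint on a space $L^2(\mu)$, with $\|\one_{A\leq e}\|^2_{L^2\to L^\infty}\leq\nu(e)$. Let $(w_k)$ be orthonormal, $0\leq\lambda_k\leq\lambda$ and $\sigma=\sum\lambda_k|w_k|^2$. Bessel's inequality gives $\sum\lambda_k|\one_{A\leq e}w_k|^2\leq\lambda\nu(e)$ almost everywhere. Since $A=\int_0^\infty\one_{A>e}\dd e$, the triangle inequality in $\ell^2$ yields
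\begin{equation}\label{eq:Rumin}
 \sum_k\lambda_k\|A^{1/2}w_k\|^2\geq\int\!\!\int_0^\infty\Big(\sqrt\sigma-\sqrt{\lambda\nu(e)}\Big)_+^2\dd e\dd\mu .
\end{equation}
Take $A=(|\opp|-R)_+^2$ with $R\geq0$, so that $\nu(e)=Ch^{-d}(R+\sqrt e)^d$. If $0\leq\gamma\leq\Lambda h^d$, we get
\begin{equation}\label{eq:LT}
 \int_{\{\rho_\gamma>C\Lambda R^d\}}\rho_\gamma^{1+2/d}\leq C\Lambda^{2/d}\Tr\big((|\opp|-R)_+^2\gamma\big).
\end{equation}
For $R=0$ this is the Lieb--Thirring inequality.

Now let $\T=\R^d/(L\mathbb Z)^d$ and let $\varphi\in C^\infty(\T)$ be such that $G:=\mathrm{Id}+\nabla^2\varphi$ is positive definite. Functions on $\T$ are identified with periodic functions on $\R^d$. We set $\delta:=\det G$, $Q_0:=|G^{1/2}\nabla\ln\delta|^2$ and
\[
 Q_1:=\sum_{\alpha,\beta}(G^{-1})_{\alpha\beta}\tr(\partial_\alpha G\,\partial_\beta G),\quad
 Q_2:=\sum_{\alpha,\beta}G_{\alpha\beta}\tr(G^{-1}\partial_\alpha G\,G^{-1}\partial_\beta G),\quad Q:=Q_1+Q_2 .
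\]
The identity below comes from differentiating the Monge--Amp\`ere operator twice, as in the Sobolev estimates of Kolesnikov \cite{Kol}.

\begin{lem}\label{lem:Hessian}
One has $Q_0\leq d\,Q_2$, $|\divg G^{1/2}|^2\leq d\,Q_1$ and
\begin{equation}\label{eq:Bohm}
 -\int_\T G:\nabla^2\delta=\int_\T\delta\,(Q-Q_0).
\end{equation}
\end{lem}

\begin{proof}
At a given point, choose orthonormal coordinates in which $G$ is diagonal, with entries $g_\alpha$. In terms of the symmetric tensor $\varphi_{\alpha\beta k}$ of third derivatives,
\begin{gather*}
 Q_1=\sum_{\alpha,\beta,k}\frac{\varphi_{\alpha\beta k}^2}{g_k},\qquad
 Q_2=\sum_{\alpha,\beta,k}\frac{g_k\,\varphi_{\alpha\beta k}^2}{g_\alpha g_\beta},\\
 Q_0=\sum_kg_k\Big(\sum_\alpha\frac{\varphi_{\alpha\alpha k}}{g_\alpha}\Big)^2,\qquad
 (\divg G^{1/2})_\alpha=\sum_\beta\frac{\varphi_{\alpha\beta\beta}}{\sqrt{g_\alpha}+\sqrt{g_\beta}} .
\end{gather*}
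The two inequalities follow from the Cauchy--Schwarz inequality. Next, by the symmetry of fourth derivatives,
\[
 \partial_\alpha\partial_\beta\ln\delta=G^{-1}:\nabla^2G_{\alpha\beta}-\tr(G^{-1}\partial_\alpha G\,G^{-1}\partial_\beta G).
\]
Multiply by $-\delta G_{\alpha\beta}$, sum and integrate. The cofactor matrix $\delta G^{-1}$ is divergence free, so one integration by parts gives $-\int\delta\,G:\nabla^2\ln\delta=\int\delta\,(Q_1+Q_2)$. Since $\delta\,G:\nabla^2\ln\delta=G:\nabla^2\delta-\delta Q_0$, this is \eqref{eq:Bohm}.
\end{proof}

The function $Q$ compensates for the variations of $G$ in the following inequality, whose constant does not depend on $G$. Going from a Sobolev inequality to a Lieb--Thirring inequality is in the spirit of \cite{FLS,Rum}.

\begin{prop}\label{prop:LTG}
Let $u\in C^\infty(\T,\R^d)$ and let $0\leq\gamma\leq\Lambda h^d$ be represented by $\Psi\in H^1$. Then
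\[
 \int_{\R^d}\big|G^{1/2}(\opp-u)\Psi\big|^2+\hbar^2Q\rho_\gamma\ \geq\ c\,\Lambda^{-2/d}\int_{\R^d}\delta^{1/d}\rho_\gamma^{1+2/d}.
\]
\end{prop}

\begin{proof}
\step{1. A Nash inequality}
Serre's inequality \cite{Ser1,Ser2} states that a smooth compactly supported field $S$ of nonnegative symmetric matrices on $\R^d$ satisfies
\[
 \int(\det S)^{\frac1{d-1}}\leq C\,\|\divg S\|_{L^1}^{\frac d{d-1}} .
\]
Let $\mathrm d\mu=\delta^{-1/2}\mathrm dx$, and let $A_u$ be the self-adjoint operator on $L^2(\mu)$ given by the closed form
\[
 q_u[w]:=\int\big(|G^{1/2}(-i\nabla-u/\hbar)w|^2+Q|w|^2\big)\dd\mu,\qquad w\in H^1(\R^d).
\]
For real $w\in C^\infty_c$, take $S=w^2\delta^{-1/2}G^{1/2}$. Then $(\det S)^{\frac1{d-1}}=|w|^{\frac{2d}{d-1}}\delta^{-1/2}$, and Lemma~\ref{lem:Hessian} gives
\[
 |\divg S|\leq C\,|w|\,\big(|G^{1/2}\nabla w|+\sqrt Q\,|w|\big)\,\delta^{-1/2}.
\]
Hence $\|w\|^2_{L^{2d/(d-1)}(\mu)}\leq C\|w\|_{L^2(\mu)}\,q_0[w]^{1/2}$. Interpolating $L^2$ between $L^1$ and $L^{2d/(d-1)}$, we find
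\[
 \|w\|_{L^2(\mu)}^{2+4/d}\leq C\,q_0[w]\,\|w\|_{L^1(\mu)}^{4/d}.
\]

\step{2. Spectral projections}
As $Q\geq0$, the semigroup $e^{-tA_0}$ is positivity preserving and contracts $L^1(\mu)$. Nash's argument therefore gives $\|e^{-tA_0}\|_{L^2\to L^\infty}\leq Ct^{-d/4}$. The diamagnetic inequality $|e^{-tA_u}w|\leq e^{-tA_0}|w|$ transfers this bound to $A_u$. We refer to \cite{Ouh} for these two standard facts; here all the coefficients are smooth and periodic. Choosing $t=1/e$ for a given energy level $e>0$, we obtain $\|\one_{A_u\leq e}\|^2_{L^2\to L^\infty}\leq Ce^{d/2}$.

If $(\lambda_k,\psi_k)$ are the eigenvalues and eigenfunctions of $\gamma$, the functions $w_k=\delta^{1/4}\psi_k$ are orthonormal in $L^2(\mu)$, and $\sigma=\delta^{1/2}\rho_\gamma$. By \eqref{eq:Rumin},
\[
 \hbar^2\sum_k\lambda_kq_u[w_k]\geq c\,\Lambda^{-2/d}\int\sigma^{1+2/d}\dd\mu=c\,\Lambda^{-2/d}\int\delta^{1/d}\rho_\gamma^{1+2/d}\dd x .
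\]
Finally $\hbar^2q_u[w_k]\leq\int2|G^{1/2}(\opp-u)\psi_k|^2+\hbar^2(Q+Q_0/8)|\psi_k|^2\dd x$, and $Q_0\leq d\,Q$.
\end{proof}

\section{Conservation laws}\label{sec:laws}

\subsection{Conservation of energy}
The \eqref{eq:Hartree} equation reads $i\hbar\partial_t\Psi=H\Psi$ with $V=K*|\Psi|^2$. By the inequalities of Young, Hardy and Sobolev, if $\Psi\in H^1$ then $V\in L^\infty$, multiplication by $E$ maps $H^1$ to $L^2$, and the nonlinearity is locally Lipschitz on $H^1(\R^d,\ell^2)$. So there is a unique local solution in $C_tH^1\cap C^1_tH^{-1}$, and it conserves the energy $M_2+\int\rho V$. Moreover $\op(t)=U(t)\op^\init U(t)^*$, where $U$ is the unitary propagator of $H$. In particular, the trace and the bound $\op\leq\Lambda h^d$ are conserved.

Under \eqref{hyp:K}, we write
\begin{equation}\label{eq:split}
 K=K_1+K_2,\qquad\|K_1\|_{L^\ab}+\|\nabla K_1\|_{L^\bb}\leq\eta,\qquad K_2\in W^{1,\infty},
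\end{equation}
with $K_1$ and $K_2$ even, and we set $V_l=K_l*\rho$. Any $\eta>0$ can be achieved, by moving a mollification of $K_1$ into $K_2$ and using $W^{1,\bb}\subset L^\ab$. We fix $\eta$ small in terms of $d$ and $\Lambda$. By Young's and H\"older's inequalities and \eqref{eq:LT},
\[
 \Big|\int\rho V_1\Big|\leq\eta\,\|\rho\|^2_{L^{(2\ab)'}}\leq\eta\Big(1+\int\rho^{1+2/d}\Big)\leq\eta+\tfrac12M_2 .
\]
Under \eqref{hyp:K2}, the Hardy--Littlewood--Sobolev inequality gives in the same way $0\leq\int\rho V\leq CM_2$. In both cases the solution is global, and
\begin{equation}\label{eq:M2}
 \sup_{t\geq0}M_2(t)\leq C(d,K,\Lambda)\,(1+M_2(0)).
\end{equation}

\subsection{Local conservation of mass and momentum}
Let $V$ be as above and let $\Phi,\mathcal R\in C_tH^1(\R^d,\ell^2)$ satisfy
\begin{equation}\label{eq:forced}
 i\hbar\,\partial_t\Phi=H\Phi+\hbar\,\mathcal R .
\end{equation}
A direct computation shows that the functions $(\rho,j,\Pi)$ associated with $\Phi$ solve, in the sense of distributions,
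\begin{equation}\label{eq:hydro}
 \partial_t\rho+\divg j=S,\qquad\partial_tj+\divg\Pi-\tfrac{\hbar^2}4\nabla\Delta\rho=F,
\end{equation}
with
\begin{equation}\label{eq:SF}
 S=2\im\langle\Phi,\mathcal R\rangle,\qquad F=|\Phi|^2E+2\im\langle\opp\Phi,\mathcal R\rangle-\hbar\nabla\re\langle\Phi,\mathcal R\rangle .
\end{equation}

\section{Space-time integrability of the density}\label{sec:spacetime}

\subsection{Classical case}
The following formal computation serves only as a guide. Let $0\leq f\leq\Lambda$ solve \eqref{eq:Vlasov}, with mass $m$. Let $\nabla\phi(t)$ be the optimal transport map from $\rho_f(t)$ to a uniform density on the unit ball. With $G=\nabla^2\phi$ and $u=-G^{-1}\nabla\partial_t\phi$, one finds
\[
 \dt\iint\xi\cdot\nabla\phi\,f=\iint|G^{1/2}(\xi-u)|^2f+\int\rho_fE_f\cdot\nabla\phi .
\]
The first term on the right is at least $c\Lambda^{-2/d}\int(\det G)^{1/d}\rho_f^{1+2/d}$, and $\det G=c\rho_f/m$. As $|\nabla\phi|\leq1$, integration in time bounds $\iint\rho_f^{1+3/d}$. Serre's argument transports a density in space-time. We transport the spatial density itself at each time, because this allows us to apply \eqref{eq:Bohm} to the quantum term in \eqref{eq:hydro}.

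\subsection{Quantum case}

\begin{prop}\label{prop:Morawetz}
Let $J$ be a compact interval. For $t\in J$, let $0\leq\gamma(t)\leq\Gamma(t)$ be operators such that $\Tr((1+|\opp|^2)\Gamma)$ is bounded and $\gamma\leq\Lambda h^d$. Assume that $(\rho_\Gamma,j_\Gamma,\Pi_\Gamma)$ solves \eqref{eq:hydro} with $S=0$, and that $\rho_\Gamma,j_\Gamma\in C(J,W^{k,1})$ and $\Pi_\Gamma,F\in L^1(J,W^{k,1})$ for all $k$. Then, with $m=\Tr\Gamma$,
\[
 \int_J\!\int_{\R^d}\rho_\gamma^{1+3/d}\leq C_d\,\Lambda^{2/d}m^{1/d}\Big(\sup_J\|j_\Gamma\|_{L^1}+\|F\|_{L^1(J\times\R^d)}\Big).
\]
\end{prop}

\begin{proof}
\step{1. The multiplier}
We may assume $m>0$. Let $L>0$ and write $\overline v=\sum_{k\in\mathbb Z^d}v(\cdot+Lk)$. The functions
\[
 \varrho:=\overline{\rho_\Gamma}+mL^{-d},\qquad j:=\overline{j_\Gamma},\qquad\Pi:=\overline{\Pi_\Gamma}
\]
solve \eqref{eq:hydro} on $\T$ with sources $0$ and $\overline F$. The function $\varrho$ is positive, has mass $2m$, and belongs to $C^1(J,C^k(\T))$ for all $k$. For any smooth positive function of mean one on $\T$, the periodic Monge--Amp\`ere equation has a unique smooth admissible solution of mean zero \cite{Li,CE}. This defines $\varphi(t)$ by
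\[
 G:=\mathrm{Id}+\nabla^2\varphi>0,\qquad\delta=\det G=\frac{L^d\varrho}{2m}.
\]
The linearized operator $\divg(\delta G^{-1}\nabla\,\cdot\,)$ is invertible between H\"older spaces of functions of mean zero. By the implicit function theorem, $\varphi\in C^1(J,C^k(\T))$ for all $k$. Along a coordinate line, $\partial_\alpha\varphi$ is $L$-periodic, vanishes somewhere, and has derivative at least $-1$. Hence $|\nabla\varphi|\leq\sqrt d\,L$.

\step{2. The Morawetz identity}
Set $u:=-G^{-1}\nabla\partial_t\varphi$. Differentiating the Monge--Amp\`ere equation in time gives $\partial_t\varrho=-\divg(\varrho u)$, so that $\divg(j-\varrho u)=0$. Testing against $\partial_t\varphi$, we get $\int j\cdot Gu=\int\varrho\,u\cdot Gu$, and thus
\[
 \int_\T j\cdot\nabla\partial_t\varphi=\int_\T-2j\cdot Gu+\varrho\,u\cdot Gu .
\]
Also $\int\nabla\Delta\varrho\cdot\nabla\varphi=-\int G:\nabla^2\varrho$. The momentum equation and \eqref{eq:Bohm} now give
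\begin{equation}\label{eq:Mor}
 \dt\int_\T j\cdot\nabla\varphi+\int_\T\tr\Pi-\int_\T\overline F\cdot\nabla\varphi=\mathcal K+\frac{\hbar^2}4\int_\T\varrho\,(Q-Q_0),
\end{equation}
where $\mathcal K:=\int_\T G:\Pi-2j\cdot Gu+\varrho\,u\cdot Gu$.

\step{3. Coercivity}
If $\Xi$ represents $\Gamma$, the integrand of $\mathcal K$ is the periodization of $|G^{1/2}(\opp-u)\Xi|^2$, plus the nonnegative term $mL^{-d}u\cdot Gu$. Since $\frac\hbar2\nabla\rho_\Gamma=\re\langle\Xi,i(\opp-u)\Xi\rangle$, the Cauchy--Schwarz inequality shows that $\mathcal K\geq\frac{\hbar^2}4\int\varrho Q_0$. Using $Q_0\leq d\,Q$, we deduce
\[
 \mathcal K-\frac{\hbar^2}4\int_\T\varrho Q_0\geq\frac1{2d}\Big(\mathcal K-\frac{\hbar^2}4\int_\T\varrho Q_0\Big)\geq\frac{\mathcal K}{2d}-\frac{\hbar^2}8\int_\T\varrho Q .
\]
So the right-hand side of \eqref{eq:Mor} is at least $\frac1{2d}\mathcal K+\frac{\hbar^2}8\int\varrho Q$. In this expression we discard the contributions of $\Gamma-\gamma$ and of $mL^{-d}$, which are nonnegative, and we unfold the integrals to $\R^d$. Proposition~\ref{prop:LTG} and $\delta\geq L^d\rho_\gamma/(2m)$ give the lower bound
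\[
 c\,\Lambda^{-2/d}\,L\,m^{-1/d}\int_{\R^d}\rho_\gamma^{1+3/d}.
\]
The integral over $J$ of the left-hand side of \eqref{eq:Mor} is at most
\[
 \sqrt d\,L\,\Big(2\sup_J\|j_\Gamma\|_{L^1}+\|F\|_{L^1}\Big)+\int_J\Tr(|\opp|^2\Gamma)\dd t .
\]
We divide by $L$ and let $L\to\infty$.
\end{proof}

A cut-off in momentum destroys the conservation of mass. We restore it by adding free wave packets, which bring in the mass that is gained and carry away the mass that is lost.

\begin{prop}\label{prop:local}
Let $\Phi$ solve \eqref{eq:forced} on $J$, and assume that the associated operator is at most $\Lambda h^d$. Set $m=\sup_J\|\Phi\|_{L^2}^2$.
\begin{enumerate}
\item[(i)] If $\mathcal R=0$, then
\[
 \int_J\!\int|\Phi|^{2+6/d}\leq C_d\Lambda^{2/d}m^{1/d}\Big(m^{1/2}\sup_J\|\opp\Phi\|_{L^2}+\int_J\!\int|E||\Phi|^2\Big).
\]
\item[(ii)] If $\Phi=\one_{|\opp|\leq2N}\Phi$ and $\cD:=\int_J\int|E||\Phi|^2+(N|\Phi|+|\opp\Phi|)\,|\mathcal R|$, then
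\[
 \int_J\!\int|\Phi|^{2+6/d}\leq C_d\Lambda^{2/d}m^{1/d}(Nm+\cD).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $g$ be a centered Gaussian probability density of width $\ell$. Let $\gamma$ be the average, with weight $g$, of the translates of the operator associated with $\Phi$. Then $\gamma\leq\Lambda h^d$, $\rho_\gamma=g*|\Phi|^2$, and $(\rho_\gamma,j_\gamma,\Pi_\gamma)$ solves \eqref{eq:hydro} with sources $g*S$ and $g*F$. For (i), apply Proposition~\ref{prop:Morawetz} with $\Gamma=\gamma$ and let $\ell\to0$, using Fatou's lemma.

For (ii), we cut $J$ into at most $1+\cD/(Nm)$ intervals, on each of which the integral defining $\cD$ is at most $Nm$. It suffices to bound the contribution of one such interval $[t_0,t_1]$ by $C\Lambda^{2/d}m^{1/d}Nm$. Take $\ell=\hbar/N$. By \eqref{eq:SF}, on this interval
\[
 \|S\|_{L^1_{t,x}}\leq2m,\qquad\|g*F\|_{L^1_{t,x}}\leq CNm .
\]
Let $P_{t,y}$ be the orthogonal projection on $e^{it\hbar\Delta/2}\sqrt{g(\cdot-y)}$, and define
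\[
 \Gamma(t):=\gamma(t)+\int_{t_0}^t\!\int S_-(t',y)P_{t-t',y}\dd y\dd t'+\int_t^{t_1}\!\!\int S_+(t',y)P_{t-t',y}\dd y\dd t' ,
\]
where $S=S_+-S_-$ with $S_\pm\geq0$. Each $P_{t,y}$ satisfies \eqref{eq:hydro} without sources. At $t=0$ its density is $g(\cdot-y)$ and its current vanishes. Therefore $\Gamma$ satisfies \eqref{eq:hydro} with mass source $g*(S+S_--S_+)=0$ and force $g*F$. The regularity required in Proposition~\ref{prop:Morawetz} holds because all the terms are convolutions with Schwartz functions. Moreover $\Tr\Gamma\leq3m$, and $\|j_\Gamma\|_{L^1}\leq CNm$ since $\|\opp\sqrt g\|_{L^2}\leq CN$. We obtain the desired bound for $\iint(g*|\Phi|^2)^{1+3/d}$.

Finally, the Fourier transform of $|\Phi|^2$ is supported in a ball of radius $C/\ell$. Hence $|\Phi|^2$ is the convolution of $g*|\Phi|^2$ with a function whose $L^1$ norm depends only on $d$.
\end{proof}

We define $r_1$ by $\frac1{r_1}=\frac12-\frac1{4\bb}$. By H\"older's inequality, any function $\sigma\geq0$ satisfies
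\begin{equation}\label{eq:Holder}
 \|\sigma\|^2_{L^{r_1/2}}\leq\|\sigma\|_{L^1}^{1-3/d}\int\sigma^{1+3/d}\ \text{ if }d\geq3,\qquad
 \|\sigma\|^2_{L^{r_1/2}}\leq\|\sigma\|_{L^1}^{1/3}\Big(\int\sigma^{5/2}\Big)^{2/3}\ \text{ if }d=2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:spacetime}]
By Proposition~\ref{prop:local} (i) and \eqref{eq:M2},
\[
 \int_0^T\!\!\int\rho^{1+3/d}\leq C+C_d\Lambda^{2/d}\int_0^T\!\!\int\rho|E|,
\]
and the right-hand side is finite since $E\Psi\in C_tL^2$. Under \eqref{hyp:K}, Young's inequality, \eqref{eq:split} and \eqref{eq:Holder} give
\[
 \int\rho|E|\leq\eta\,\|\rho\|^2_{L^{r_1/2}}+\|\nabla K_2\|_{L^\infty}\leq\eta\int\rho^{1+3/d}+C,
\]
and the first term is absorbed. Under \eqref{hyp:K2}, we have $\int\rho|E|\leq C\|\rho\|^2_{L^{r_1/2}}$ by the Hardy--Littlewood--Sobolev inequality. The mass of $\rho\one_{\rho>\lambda}$ is at most $C\lambda^{-2/d}$, by \eqref{eq:LT} and \eqref{eq:M2}. Applying \eqref{eq:Holder} to $\rho\one_{\rho\leq\lambda}$ and to $\rho\one_{\rho>\lambda}$, we find
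\[
 \int\rho|E|\leq C\lambda^{3/d}+C\lambda^{-\frac2d(1-\frac3d)}\int\rho^{1+3/d}.
\]
As $d\geq4$, the last term is absorbed for $\lambda$ large.
\end{proof}

\section{Propagation of moments}\label{sec:moments}

We show that any power decay of the momentum distribution improves itself, until it reaches the decay of the initial datum. A classical iteration on tails, along characteristics, appears in \cite{Kat}. We assume \eqref{hyp:K}, and give the changes needed for \eqref{hyp:K2} at the end.

We fix $d,K,n,\Lambda,M$, and we consider at once all $\hbar>0$, all $T>0$ and all solutions satisfying the assumptions of Theorem~\ref{th:moments}. In this section, $A\lesssim B$ means $A\leq C(1+T)^\kappa B$, with $C$ and $\kappa$ independent of $\hbar$, of $T$, of the solution and of the dyadic parameters. We write $A\la B$ if $A\lesssim N_{\max}^\varepsilon B$ for every $\varepsilon>0$, where $N_{\max}$ is the largest dyadic parameter involved; $C$ and $\kappa$ may then depend on $\varepsilon$. Comparisons between dyadic parameters involve absolute constants only.

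\subsection{Dyadic estimates}

Let $\chi$ be smooth, radial and nonincreasing, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Set $\chi_1=\chi$ and $\chi_N(\xi)=\chi(\xi/N)-\chi(2\xi/N)$ for $N=2,4,8,\dots$. Define
\[
 \Psi_N:=\chi_N(\opp)\Psi,\qquad m_N:=\sup_{[0,T]}\|\Psi_N\|_{L^2}^2\leq1,\qquad
 s:=\sup\{\sigma\leq n:\ m_N\lesssim N^{-\sigma}\}.
\]
By \eqref{eq:M2}, $s\geq2$. By definition, $m_N\la N^{-s}$. Our aim is to prove that $s=n$, with a summable remainder.

The operator $e^{iy\cdot\opp}$ is the translation by $\hbar y$. We call $\int e^{iy\cdot\opp}\Phi\dd\nu(y)$ an \emph{average of translates} of $\Phi$, and the total variation of the complex measure $\nu$ its \emph{weight}. Thus $\Psi_N$ is an average of translates of $\Psi$ of weight $O(1)$, and $\opp\Psi_N$ is an average of translates of $\Psi_N$ of weight $O(N)$. For a function $W$ we have
\begin{equation}\label{eq:comm}
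 \frac1\hbar\,[e^{iy\cdot\opp},W]=\Big(\int_0^1y\cdot\nabla W(\cdot+\lambda\hbar y)\dd\lambda\Big)\,e^{iy\cdot\opp}.
\end{equation}
So $\hbar^{-1}[\chi_N(\opp),W]\Phi$ is an average, of weight $O(1/N)$, of products of a translate of $\nabla W$ and a translate of $\Phi$. The same holds for $\chi_N^2$.

Let $\frac1{r_2}=\frac12-\frac1{2\bb}$ and $\frac1{r_*}=\frac12-\frac1{2\ab}$, so that $2\leq r_1\leq r_*\leq r_2\leq\infty$. On $[0,T]\times\R^d$ we use the spaces
\[
 X=L^\infty_tL^2_x,\qquad Y=L^4_tL^{r_1}_x,\qquad Z=L^\infty_tL^{r_2}_x,\qquad Z_*=L^\infty_tL^{r_*}_x .
\]
When $d=3$, $(r_1,r_*,r_2)=(4,6,\infty)$. From $\op\leq\Lambda h^d$ and Bessel's inequality we get
\begin{equation}\label{eq:Pauli}
 |\Psi_N(t,x)|^2\leq\Lambda\int\chi_N^2\lesssim N^d .
\end{equation}
Since $d/\bb\leq3$, $d/\ab\leq2$ and $r_*\leq6$, interpolation with $L^2$ yields
\begin{equation}\label{eq:XZ}
 \|\Psi_N\|_X\la N^{-s/2},\qquad\|\Psi_N\|_Z\lesssim N^{3/2},\qquad\|\Psi_N\|_{Z_*}\la N^{1-s/6}.
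\end{equation}
The function $\Psi_N$ solves \eqref{eq:forced} with $\mathcal R_N=\hbar^{-1}[\chi_N(\opp),V]\Psi$. Let $\cD_N$ be the corresponding quantity in Proposition~\ref{prop:local} (ii), with $J=[0,T]$. That proposition and \eqref{eq:Holder} give
\begin{equation}\label{eq:Y}
 \|\Psi_N\|_Y^4\lesssim m_N^{1/3}\,(Nm_N+\cD_N).
\end{equation}
Indeed, for $d\geq3$ one obtains the factor $m_N^{1-2/d}\leq m_N^{1/3}$. For $d=2$ one obtains $(Tm_N)^{1/3}m_N^{1/3}(Nm_N+\cD_N)^{2/3}$, and $m_N\leq Nm_N+\cD_N$.

For $N_1\geq N_2\geq N_3\geq N_4$, let $I=I(N_1,\dots,N_4)$ be the supremum of
\[
 \int_0^T\!\!\int v_1v_2\,\big(|\nabla K|*(v_3v_4)\big),
\]
where $v_1,\dots,v_4$ are translates in space of $|\Psi_{N_1}|,\dots,|\Psi_{N_4}|$, taken in any order. Suppose that $\|\Psi_N\|_Y\la N^{-\tau}$ for some $\tau\in(0,s/2]$. Then
\begin{align}
 I&\la(N_1N_2)^{-s/2}(N_3N_4)^{3/2},\label{eq:I1}\\
 I&\la(N_1N_2N_3N_4)^{-\tau},\label{eq:I2}\\
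 I&\la N_1^{-s/2}(N_2N_3)^{-\tau}N_4^{3/2}.\label{eq:I3}
\end{align}
For the part $\nabla K_1\in L^\bb$, this is Young's inequality with the norms $(X,X,Z,Z)$, $(Y,Y,Y,Y)$ and $(X,Y,Y,Z)$ respectively. In each case the spatial exponents are at least $2$ and their inverses add up to $2-1/\bb$, so the order of the factors is irrelevant. For the part $\nabla K_2\in L^\infty$, the norms $(X,X,X,X)$ give a better bound. The geometric mean of \eqref{eq:I1} and \eqref{eq:I2}, with exponents $\frac{2\tau}{2\tau+3}$ and $\frac3{2\tau+3}$, is
\begin{equation}\label{eq:I}
 I\la(N_1N_2)^{-g(\tau)/2},\qquad g(\tau):=\frac{2\tau(s+3)}{2\tau+3}.
\end{equation}

\begin{lem}\label{lem:tau}
Let $\tau_0=\frac s3-\frac14$ if $s<3$, and $\tau_0=\frac s3-\frac38$ if $s\geq3$. Then $\|\Psi_N\|_Y\la N^{-\tau_0}$ and $\cD_N\la N^{-g(\tau_0)}$. Moreover
\begin{equation}\label{eq:g}
 g(\tau_0)>s-1\ \text{ if }s<3,\qquad g(\tau_0)>s-\tfrac32\ \text{ if }s\geq3 .
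\end{equation}
\end{lem}

\begin{proof}
In the two cases one computes $g(\tau_0)=s-1+\frac{6-2s}{4s+15}$ and $g(\tau_0)=s-\frac32+\frac{27}{16s+54}$, which proves \eqref{eq:g}.

Call $\tau\in(0,\tau_0]$ admissible if $\|\Psi_N\|_Y\la N^{-\tau}$. By \eqref{eq:comm} and Young's inequality, $\cD_N\lesssim\|\Psi\|_Y^4+\|\Psi\|_X^4$. This is $\lesssim1$ by Theorem~\ref{th:spacetime} and \eqref{eq:Holder}. Hence $s/12$ is admissible, by \eqref{eq:Y}.

Now let $\tau$ be admissible, and expand
\[
 \mathcal R_N=\frac1\hbar\sum_{L_1,L_2,L_3}\big[\chi_N(\opp),K*\langle\Psi_{L_1},\Psi_{L_2}\rangle\big]\Psi_{L_3}.
\]
By the Fourier supports, a term vanishes unless $\max L_l\gtrsim N$. We expand $E$ in $|E||\Psi_N|^2$ in the same way. In all the resulting contributions to $\cD_N$, at least two of the four frequencies are $\gtrsim N$. By \eqref{eq:comm} and \eqref{eq:I},
\[
 \cD_N\lesssim\sum_{N_2\gtrsim N}I(N_1,\dots,N_4)\la N^{-g(\tau)},
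\]
because the sums over $N_3$ and $N_4$ only cost logarithms. By \eqref{eq:Y}, $\min(\tau_0,\frac s{12}+\frac{g(\tau)}4)$ is admissible. The function $\tau\mapsto\frac s{12}+\frac{g(\tau)}4-\tau$ is concave and positive at $0$. It is positive at $\tau_0$ by \eqref{eq:g}. So it has a positive lower bound on $[0,\tau_0]$, and $\tau_0$ is reached in finitely many steps.
\end{proof}

\subsection{Transfer of mass between dyadic shells}

\begin{prop}\label{prop:transfer}
There exists $\varepsilon>0$ such that, for $N\geq2$ and $t\in[0,T]$,
\[
 \big|\,\|\Psi_N(t)\|_{L^2}^2-\|\Psi_N(0)\|_{L^2}^2\big|\lesssim N^{-s-\varepsilon}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:SF}, the left-hand side is at most $2\cD_N/N\la N^{-1-g(\tau_0)}$. If $s<3$, the result follows from \eqref{eq:g}. From now on we assume $s\geq3$, and we write $\tau=\tau_0\geq\frac58$.

\step{1. A modified mass}
We add two corrections, following the method of modified energies (see for instance \cite{PTV}). The first one amounts to localizing in $H$ instead of $|\opp|^2/2$, to first order in $V_1$. The second one removes an interaction between a high and a low momentum which is a time derivative.

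Let $\theta=\chi_N^2$ and
\[
 D(\xi,\zeta):=2\,\frac{\theta(\xi)-\theta(\zeta)}{|\xi|^2-|\zeta|^2},\qquad\omega(\xi):=D(\xi,0),\qquad B(\xi,\zeta):=D(\xi,\zeta)-\omega(\xi-\zeta).
\]
These symbols are smooth, since $\theta$ is a smooth function of $|\xi|^2$. They vanish when $|\xi|,|\zeta|\leq N/4$, and
\begin{equation}\label{eq:null}
 B(\xi,0)=B(0,\zeta)=0 .
\end{equation}
Each symbol $A$ among $D$, $\omega(\xi-\zeta)$ and $B$ can be written
\begin{equation}\label{eq:nu}
 A=\int e^{i(y\cdot\xi+z\cdot\zeta)}\dd\nu_A(y,z),\qquad\int\big(1+N|y|+N|z|\big)\dd|\nu_A|\leq CN^{-2}.
\end{equation}
To see this, rescale to the case where $\theta$ is supported in $\{\frac12\leq|\xi|\leq2\}$. Then $\omega\in C_c^\infty$, and $D$ vanishes when both $|\xi|$ and $|\zeta|$ exceed $2$. For large $k$, the smooth dyadic piece of $D$ on which $|\xi|\sim2^k$ has the form $2^{-2k}a_k(2^{-k}\xi,\zeta)$, with $(a_k)$ bounded in $C_c^\infty$. It contributes $O(2^{-2k})$ to \eqref{eq:nu}. The pieces with $|\zeta|\sim2^k$ are symmetric, and what remains is in $C_c^\infty$.

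For a function $W$, set $\sT_A[W]:=\int e^{iy\cdot\opp}\,W\,e^{iz\cdot\opp}\dd\nu_A$. In the momentum representation, its kernel is that of $W$ multiplied by $A(\xi,\zeta)$. Hence
\[
 \big[\tfrac12|\opp|^2,\sT_D[W]\big]=[\theta(\opp),W],
\]
and $\sT_D[W]-\sT_B[W]$ is the multiplication by the function $\omega(\opp)W$. We define
\begin{equation}\label{eq:modified}
 \mathcal M:=\|\Psi_N\|_{L^2}^2+\Tr\big(\sT_D[V_1]\op\big)-\frac12\int\rho\;\omega(\opp)V_1 .
\end{equation}
As $K_1$ and $\omega$ are even, the derivative of the last term is $-\int\rho\,\omega(\opp)\partial_tV_1$. Therefore
\begin{equation}\label{eq:dM}
 \dt\mathcal M=\frac i\hbar\Tr\big([V_2,\theta(\opp)]\op\big)+\frac i\hbar\Tr\big([V,\sT_D[V_1]]\op\big)+\Tr\big(\sT_B[\partial_tV_1]\op\big),
\end{equation}
where $\partial_tV_1=-\sum_\alpha\partial_\alpha K_1*j_\alpha$. The computation is licit for $H^1$ solutions, since $\sT_D[V_1]$ is bounded on $H^1$ and multiplication by $\partial_tV_1$ is a bounded form on $H^1$.

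The corrections in \eqref{eq:modified} and the terms of \eqref{eq:dM} are continuous multilinear forms on $H^1$, of degree $4$ or $6$ in $\Psi$. We decompose each factor dyadically and order the frequencies as $N_1\geq N_2\geq\cdots$. The forms are invariant under translations, and the symbols vanish near the origin. So only the terms with
\[
 N_1\sim N_2\gtrsim N
\]
contribute. We call the factors with frequencies $N_1$ and $N_2$ the \emph{leading} factors. Since $s\geq3$, \eqref{eq:XZ} shows that every factor has norm $\la N_1^{1/2}$ in $Z_*$.

\step{2. The corrections and the bounded part of the force}
By \eqref{eq:nu}, a dyadic term of either correction is an average, of weight $O(N^{-2})$, of expressions bounded by $\int v_1v_2\,(|K_1|*(v_3v_4))$. We put the leading factors in $L^2$ and the other two in $L^{r_*}$. As $K_1\in L^\ab$, Young's inequality gives the bound $\la N_1^{1-s}$. After summation, the corrections are $\la N^{-1-s}$ at every time.

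For the first term of \eqref{eq:dM}, we use \eqref{eq:comm}, $\nabla K_2\in L^\infty$ and the norm $X$ for the four factors. Its time integral is also $\la N^{-1-s}$.

\step{3. The term of degree six}
We have $\sT_D[V_1]=\int V_1(\cdot+\hbar y)\,e^{i(y+z)\cdot\opp}\dd\nu_D$. By \eqref{eq:comm} and \eqref{eq:nu}, the time integral of a dyadic piece of the second term of \eqref{eq:dM} is an average, of weight $O(N^{-3})$, of expressions bounded by
\begin{equation}\label{eq:six}
 \int_0^T\!\!\int v_1v_2\,\big(|\nabla K|*(v_3v_4)\big)\,\big(|K_1|*(v_5v_6)\big).
\end{equation}
For the part $\nabla K_2$, we put $v_3$ and $v_4$ in $X$. Among the other four factors, we put the two of highest frequency in $X$ and the last two in $Z_*$. This gives the bound $\la N_1^{1-s}$.

For the part $\nabla K_1$, we select two factors which are not leading, including those among $v_5,v_6$ which are not leading, and we put them in $Z_*$. We estimate the other four either in $(X,X,Z,Z)$, with the leading ones in $X$, or in $(Y,Y,Y,Y)$. All the spatial exponents lie in $[2,r_2]$, and those of $v_5$ and $v_6$ lie in $[2,r_*]$. So Young's inequality applies to both convolutions. The six inverse exponents add up to $3-\frac1\bb-\frac1\ab$, as H\"older's inequality requires. Taking the same geometric mean as for \eqref{eq:I}, we get the bound $\la N_1^{1-g(\tau)}$.

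By \eqref{eq:g}, the expression \eqref{eq:six} is thus $\la N_1^{5/2-s}$. As $s\geq3$, the sum over $N_1\gtrsim N$ converges, and the total contribution is $\la N^{-1/2-s}$.

\step{4. The main term}
Let $L_1,L_2$ be the frequencies of the two factors of $j$ in the last term of \eqref{eq:dM}. Let $L_3,L_4$ be those of the factors on the left and on the right of $\sT_B$. The current produces a weight $O(\max(L_1,L_2))$. By \eqref{eq:null}, both marginals of $\nu_B$ vanish. So in the definition of $\sT_B$ we may replace $e^{iz\cdot\opp}$ by $e^{iz\cdot\opp}-1$, or else $e^{iy\cdot\opp}$ by $e^{iy\cdot\opp}-1$. Now $(e^{iz\cdot\opp}-1)\Psi_L$ is an average of translates of $\Psi_L$ of weight $O(|z|L)$. By \eqref{eq:nu}, the total weight is at most
\[
 CN^{-3}\max(L_1,L_2)\min(L_3,L_4)\leq CN^{-3}N_1N_3 .
\]
The last inequality holds because $\min(L_3,L_4)>N_3$ implies $\max(L_1,L_2)\leq N_3$. The time integral of the last term of \eqref{eq:dM} is therefore bounded by
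\begin{equation}\label{eq:main}
 CN^{-3}\sum_{N_1\sim N_2\gtrsim N}N_1N_3\,I(N_1,\dots,N_4).
\end{equation}
Write $N_3=N_1^\alpha$ and $N_4=N_1^\beta$ with $0\leq\beta\leq\alpha\leq1$, and recall that $s=3\tau+\frac98$. By \eqref{eq:I1}--\eqref{eq:I3}, we have $N_3I\la N_1^{2-s+\min(e_1,e_2,e_3)}$, where
\[
 e_1=\alpha+\tfrac32(\alpha+\beta)-2,\quad
 e_2=\alpha-\tfrac78+\tau(1-\alpha-\beta),\quad
 e_3=\alpha-\tfrac{23}{16}+\tau(\tfrac12-\alpha)+\tfrac32\beta .
\]
We distinguish three cases, using $\tau\geq\frac58$.
\begin{itemize}
\item If $\alpha<\frac12$, then $e_1\leq4\alpha-2<0$.
\item If $\beta\geq\frac12$, then $e_2\leq\frac38\alpha-\frac9{16}<0$.
\item If $\beta<\frac12\leq\alpha$, then $e_3\leq\frac38\alpha-\frac98+\frac32\beta<0$.
\end{itemize}
The continuous function $\min(e_1,e_2,e_3)$ is negative on a compact triangle, hence at most $-\varepsilon_0$ for some $\varepsilon_0>0$. Since $s\geq3$, the sum \eqref{eq:main} converges and is $\la N^{-s-\varepsilon_0}$. Integrating \eqref{eq:dM} and collecting Steps 2 to 4 proves the proposition.
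\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moments}]
Assume \eqref{hyp:K}. The quantity $1+M_n(t)$ is comparable to $\sum_NN^n\|\Psi_N(t)\|_{L^2}^2$. In particular $\|\Psi_N(0)\|^2_{L^2}\lesssim N^{-n}$, and Proposition~\ref{prop:transfer} gives $m_N\lesssim N^{-\min(n,s+\varepsilon)}$. By the definition of $s$, this forces $s=n$. Using the proposition again, for $t\leq T$,
\[
 M_n(t)\lesssim1+M_n(0)+\sum_NN^{-\varepsilon}\lesssim1 ,
\]
which is the announced bound.

Under \eqref{hyp:K2}, take $K_1=\chi K$ and $K_2=(1-\chi)K$. In this section, the smallness in \eqref{eq:split} was used only through \eqref{eq:M2} and Theorem~\ref{th:spacetime}, which remain valid. The first bound $\cD_N\lesssim\|\Psi\|_Y^4$ in Lemma~\ref{lem:tau} follows from the Hardy--Littlewood--Sobolev inequality. All the other uses of Young's inequality concern dyadic pieces. Now $\nabla K_1\in L^r$ for all $r\in[1,\bb)$ and $K_1\in L^r$ for all $r\in[1,\ab)$, while $\bb>1$ and $r_2<\infty$. We use exponents slightly below $\bb$ and $\ab$, and compensate by slightly increasing the spatial exponent of one factor inside each convolution. By interpolation with \eqref{eq:Pauli} and H\"older's inequality in time, this costs a power of $1+T$ and an arbitrarily small power of $N_1$. Every estimate written with $\la$ is therefore unchanged, and we conclude as before.
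\end{proof}

\section{The quantum coupling estimate}\label{sec:coupling}

We follow the coupling method of \cite{GP,Laf}. It relies on Loeper's inequality \cite{Loe}: two nonnegative densities of the same mass satisfy
\begin{equation}\label{eq:Loeper}
 \|\sigma_0-\sigma_1\|_{\dot H^{-1}}^2\leq\max(\|\sigma_0\|_{L^\infty},\|\sigma_1\|_{L^\infty})\int|x-y|^2\dd\pi
\end{equation}
for every coupling $\pi$ of $\sigma_0$ and $\sigma_1$. The new point is that the momentum part of the transport cost controls the region where $\rho$ is large. In this section, the implicit constants depend only on $a,T,R,\Lambda$ and $\|f\|_{L^\infty}$.

\begin{proof}[Proof of Theorem~\ref{th:CV}]
\step{1. Evolution of the coupling}
The density $\rho_f$ is bounded. So $E_f$ is bounded and log-Lipschitz, and for every $L\geq1$
\begin{equation}\label{eq:loglip}
 |E_f(x)-E_f(y)|\lesssim L|x-y|+e^{-L}.
\end{equation}
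In particular, $f$ is transported by a characteristic flow $(x_t(z),\xi_t(z))$. Let $\Upsilon$ be a coupling of the initial data with finite cost, set $\Upsilon_t(z)=U(t)\Upsilon(z)U(t)^*$, and define
\[
 \cX:=\int\Tr\big(|y-x_t(z)|^2\Upsilon_t(z)\big)\dd z,\qquad
 \cZ:=\int\Tr\big(|\opp-\xi_t(z)|^2\Upsilon_t(z)\big)\dd z .
\]
Then $\Wh(f(t),\op(t))^2\leq\cX+\cZ$. We have $M_2(0)\leq2w^2+2R^2$, so $\cZ\lesssim1$ by \eqref{eq:M2}, and Theorem~\ref{th:spacetime} applies. The measure $\pi=\int\delta_{x_t(z)}\otimes\rho_{\Upsilon_t(z)}\dd z$ is a coupling of $\rho_f$ and $\rho$, with quadratic cost $\cX$. The Heisenberg equations $\dot y=\opp$, $\dot\opp=E(y)$ and the Cauchy--Schwarz inequality give, as in \cite{GP},
\begin{equation}\label{eq:dXZ}
 \dt\cX\leq2\sqrt{\cX\cZ},\qquad
 \dt\cZ\leq2\sqrt\cZ\,\Big(\sqrt{\mathcal I}+\big\|E_f(y)-E_f(x)\big\|_{L^2(\pi)}\Big),
\end{equation}
where $\mathcal I:=\int\rho\,|E-E_f|^2$.

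\step{2. The difference of the fields}
We claim that
\begin{equation}\label{eq:field}
 \mathcal I\lesssim\cX+\big(1+\|\rho\|_{L^2}^{4/3}\big)\,\cZ .
\end{equation}
The kernel $(1-\chi)K$ has a bounded Hessian, so its contribution to $E-E_f$ is $O(\sqrt\cX)$ pointwise. It remains to treat $K_1=\chi K$. This kernel satisfies $|\nabla K_1|\lesssim|x|^{-2}$ and $|k|^2|\widehat{K_1}(k)|\lesssim1$.

For $|\xi|\leq R$ we have $|\opp-\xi|^2\geq(|\opp|-R)_+^2$. Hence $\Tr((|\opp|-R)_+^2\op)\leq\cZ$. By \eqref{eq:LT}, there is a constant $A\geq1$ such that $\rho^\sharp:=\rho\one_{\rho>A}$ satisfies
\begin{equation}\label{eq:sharp}
 \int(\rho^\sharp)^r\lesssim\cZ\qquad\text{for }1\leq r\leq\tfrac53 .
\end{equation}
Let $\rho_f^\sharp$ be the first marginal of $\one_{\rho(y)>A}\,\pi$. It is bounded and has the same mass as $\rho^\sharp$, so it also satisfies \eqref{eq:sharp}. Set $\rho^\flat=\rho-\rho^\sharp\leq A$ and $\rho_f^\flat=\rho_f-\rho_f^\sharp$. Then $\nabla K_1*(\rho-\rho_f)=F_1-F_2+F_3$, with
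\[
 F_1=\nabla K_1*(\rho^\flat-\rho_f^\flat),\qquad F_2=\nabla K_1*\rho_f^\sharp,\qquad F_3=\nabla K_1*\rho^\sharp .
\]
Inequality \eqref{eq:Loeper}, applied to $\one_{\rho(y)\leq A}\,\pi$, gives $\|F_1\|_{L^2}^2\lesssim\cX$. The Hardy--Littlewood--Sobolev inequality and \eqref{eq:sharp} with $r=\frac65$ give $\|F_2\|_{L^2}^2+\|F_3\|_{L^2}^2\lesssim\cZ^{5/3}\lesssim\cZ$. This controls the three integrals against $\rho^\flat$. The fields $F_1$ and $F_2$ are bounded, so $\int\rho^\sharp(|F_1|^2+|F_2|^2)\lesssim\cZ$. Finally,
\[
 \int\rho^\sharp|F_3|^2\leq\|\rho^\sharp\|_{L^{9/5}}\|F_3\|^2_{L^{9/2}}\lesssim\|\rho^\sharp\|_{L^{9/5}}^3
 \leq\|\rho^\sharp\|_{L^{5/3}}^{5/3}\|\rho^\sharp\|_{L^2}^{4/3}\lesssim\cZ\,\|\rho\|_{L^2}^{4/3}.
\]
This proves \eqref{eq:field}.

\step{3. Gr\"onwall's lemma}
By Theorem~\ref{th:spacetime}, the function $\lambda(t):=1+\|\rho(t)\|_{L^2}^{2/3}$ satisfies $\int_0^T\lambda\lesssim1$. If $\nabla E_f\in L^1_tL^\infty_x$, then \eqref{eq:dXZ} and \eqref{eq:field} give
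\[
 \dt(\cX+\cZ)\lesssim\big(\lambda+\|\nabla E_f\|_{L^\infty}\big)(\cX+\cZ).
\]
Gr\"onwall's lemma and minimization over $\Upsilon$ yield \eqref{eq:CVlin}.

In the general case, we give different weights to positions and momenta, as in \cite{Iac,IL}. By \eqref{eq:loglip}, \eqref{eq:dXZ} and \eqref{eq:field},
\[
 \dt(L\cX+\cZ)\lesssim\big(\lambda+\sqrt L\big)(L\cX+\cZ)+e^{-2L}.
\]
Thus $\Wh(f(t),\op(t))^2\lesssim e^{C\sqrt L}(Lw^2+e^{-2L})$. The choice $L=1+|\ln w|$ gives \eqref{eq:CVlog}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CLS} J.~J. Chong, L.~Lafleche and C.~Saffirio. Global-in-time semiclassical regularity for the Hartree--Fock equation. \emph{J. Math. Phys.}, 63:081904, 2022.

\bibitem{CY} J.~J. Chong and Z.~You. A gauge-covariant semiclassical limit from the magnetic Hartree--Fock equation to the magnetic Vlasov--Poisson equation. arXiv:2609.16511, 2026.

\bibitem{CE} D.~Cordero-Erausquin. Sur le transport de mesures p\'eriodiques. \emph{C. R. Acad. Sci. Paris S\'er. I}, 329:199--202, 1999.

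\bibitem{FLS} R.~L. Frank, E.~H. Lieb and R.~Seiringer. Equivalence of Sobolev inequalities and Lieb--Thirring inequalities. In \emph{XVIth International Congress on Mathematical Physics}. World Scientific, 2010.

\bibitem{GP} F.~Golse and T.~Paul. The Schr\"odinger equation in the mean-field and semiclassical regime. \emph{Arch. Ration. Mech. Anal.}, 223:57--94, 2017.

\bibitem{Iac} M.~Iacobelli. A new perspective on Wasserstein distances for kinetic problems. \emph{Arch. Ration. Mech. Anal.}, 244:27--50, 2022.

\bibitem{IL} M.~Iacobelli and L.~Lafleche. Enhanced stability in quantum optimal transport pseudometrics: from Hartree to Vlasov--Poisson. arXiv:2401.05773, 2024.

\bibitem{Kat} E.~Katriadakis. Global well-posedness for the four-dimensional repulsive Vlasov--Poisson system and for Vlasov--Riesz equations. arXiv:2609.09512, 2026.

\bibitem{Kol} A.~V. Kolesnikov. On Sobolev regularity of mass transport and transportation inequalities. arXiv:1007.1103, 2010.

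\bibitem{Laf} L.~Lafleche. Propagation of moments and semiclassical limit from Hartree to Vlasov equation. \emph{J. Stat. Phys.}, 177:20--60, 2019. arXiv:1809.04544.

\bibitem{Laf2} L.~Lafleche. Global semiclassical limit from Hartree to Vlasov equation for concentrated initial data. arXiv:1902.08520, 2019.

\bibitem{LS} L.~Lafleche and C.~Saffirio. Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations. \emph{Anal. PDE}, 16:891--926, 2023.

\bibitem{Li} Y.~Y. Li. Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type. \emph{Comm. Pure Appl. Math.}, 43:233--271, 1990.

\bibitem{LPa} P.-L. Lions and T.~Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana}, 9:553--618, 1993.

\bibitem{LPe} P.-L. Lions and B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.}, 105:415--430, 1991.

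\bibitem{Loe} G.~Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.}, 86:68--79, 2006.

\bibitem{Ouh} E.~M. Ouhabaz. \emph{Analysis of Heat Equations on Domains}. Princeton University Press, 2005.

\bibitem{Pf} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations}, 95:281--303, 1992.

\bibitem{PTV} F.~Planchon, N.~Tzvetkov and N.~Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE}, 10:1123--1147, 2017.

\bibitem{Rum} M.~Rumin. Balanced distribution-energy inequalities and related entropy bounds. \emph{Duke Math. J.}, 160:567--597, 2011.

\bibitem{Ser1} D.~Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e C}, 35:1209--1234, 2018.

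\bibitem{Ser2} D.~Serre. Compensated integrability. Applications to the Vlasov--Poisson equation and other models in mathematical physics. \emph{J. Math. Pures Appl.}, 127:67--88, 2019.

\bibitem{Wang} Z.~Wang. A critical density estimate for the Vlasov--Poisson system: energy conservation and moment propagation. arXiv:2607.26840, 2026.

\end{thebibliography}

\end{document}
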